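\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sd}{\mathrm{Sd}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Bounded cohomology and elementary diffeomorphisms]
{On bounded cohomology and elementary diffeomorphisms of three- and four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every closed manifold $M$ of dimension three or four and
$1\leq r\leq\infty$, the group $\Diff^r(M)_0$ has no bounded cohomology in any
positive degree. Consequently $\Diff^r(M)$ has the same bounded cohomology as the
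mapping class group of $M$. The proof applies to the compactly supported
diffeomorphisms of any manifold of dimension at least three. For the three-sphere,
it settles all the degrees left open for diffeomorphisms by N.~Monod and S.~Nariman
in their work on a question of \'E.~Ghys.
\end{abstract}

\maketitle

\section{\textbf{Introduction and main results}}\label{sec:intro}

All manifolds below are smooth, second countable and without boundary. They need
not be compact, connected or orientable. We write $V$ for such a manifold, $n$ for
its dimension, and $M$ for a closed manifold. A regularity
$r\in\{1,2,\ldots,\infty\}$ is fixed once and for all. The symbol $\Diff^r_c(V)_0$
denotes the group of $C^r$ diffeomorphisms of $V$ that are isotopic to the identity
through a compactly supported isotopy. Whenever we take cohomology, groups are
discrete and coefficients are real.

\begin{defn}
For a group $G$, let $C_b^q(G)=\ell^\infty(G^{q+1})^G$ be the space of bounded
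functions on $G^{q+1}$ that are invariant under left translation. With the
simplicial coboundary these spaces form a complex, whose cohomology $H_b^*(G)$ is
the \textit{bounded cohomology} of $G$. We call $G$ \textit{boundedly acyclic} if
$H_b^q(G)=0$ for all $q>0$.
\end{defn}

Basic references are \cite{Gr} and \cite{Mon1}. For diffeomorphism groups, bounded
cohomology records which characteristic numbers of flat bundles obey an inequality
of Milnor--Wood type. In degree two it also contains the homogeneous
quasi-homomorphisms, modulo homomorphisms.

In dimensions one and two it is often non-zero. The bounded cohomology of
$\Diff^r(S^1)_0$ is a polynomial ring on the Euler class \cite{MN}. J.~Bowden,
S.~Hensel and R.~Webb \cite{BHW} found an infinite-dimensional space of
quasi-homomorphisms on $\Diff^\infty(M)_0$ for closed orientable surfaces $M$ of
positive genus. In contrast, D.~Burago, S.~Ivanov and L.~Polterovich \cite{BIP}
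showed that $\Diff^\infty(M)_0$ is uniformly perfect for spheres and closed
three-manifolds. T.~Tsuboi \cite{Ts1,Ts2} extended this to all closed manifolds of
dimension at least five, and to four-manifolds without $2$-handles.

In higher degrees, bounded acyclicity is known for several open manifolds. The
first result is that of S.~Matsumoto and S.~Morita \cite{MM} on compactly supported
homeomorphisms of $\R^n$. It has been extended to compactly supported
diffeomorphisms of products $M\times\R^m$ with $m\geq1$ \cite{MN} and of portable
manifolds \cite{CFLM}, and to all orientation-preserving diffeomorphisms of $\R^n$
\cite{FMN}. For closed manifolds, the closest earlier result is the following. Its
second part, with its analogue for homeomorphisms, answers a question of Ghys
\cite[Question F.1]{La}.

\begin{thm}\label{thm:MN}$($\cite{MN}$)$
For $n\geq2$, the group $H_b^q(\Diff^r(S^n)_0)$ vanishes for $q=2,3$. If $r\neq4$,
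then $H_b^4(\Diff^r(S^3)_0)$ also vanishes.
\end{thm}

The method of \cite{MN} stops at these degrees because it needs information on the
diffeomorphism groups of spheres with several holes. To our knowledge, the bounded
cohomology of $\Diff^r(M)_0$ has not been determined in all degrees for a single
closed manifold of dimension three or four. We determine it for all of them.

\begin{thm}\label{thm:main}$($Main Theorem\,$)$
Let $M$ be a closed manifold of dimension three or four, and let
$1\leq r\leq\infty$. Then $\Diff^r(M)_0$ is boundedly acyclic. More generally,
$\Diff^r_c(V)_0$ is boundedly acyclic for every manifold $V$ of dimension
$n\geq3$.
\end{thm}

Thus no non-zero class of positive degree in $H^*(\Diff^r(M)_0;\R)$ is bounded. We
also obtain a description for the whole diffeomorphism group.

\begin{thm}\label{thm:mcg}
Let $M$ be a closed manifold of dimension at least three. Then the projection to
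the mapping class group induces an isomorphism
$$
H_b^*(\pi_0\Diff^r(M))\cong H_b^*(\Diff^r(M)).
$$
\end{thm}

For example, $\Diff^\infty(M)$ is boundedly acyclic when $M$ is $S^3$ or a closed
hyperbolic three-manifold, because the mapping class group is then finite
\cite{Ce,Ga}. It is also boundedly acyclic for $M=S^4$, whose mapping class group is
unknown but has an abelian subgroup of index two.

The geometric content of Theorem~\ref{thm:main} lies in the next statement. It
concerns a group $\cP_d(V)$ of isotopies with $d$ parameters. Roughly, a family of
isotopies is $\delta$-tame if, over each set of diameter at most $\delta$, it is
constant near a codimension two skeleton of $V$. The precise meaning is given in
Definitions~\ref{def:groups} and~\ref{def:tame}.

\begin{thm}\label{thm:fill}
Let $n\geq3$, $d\geq0$, $q\geq1$ and $0<\delta\leq1$. Every $\delta$-tame map from
the unit sphere of $\R^q$ to $\cP_d(V)$ extends to a $\delta'$-tame map on the unit
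ball, where
$$
\delta'=\frac{\delta}{48(n+d)}.
$$
\end{thm}

The point is that $\delta'$ does not depend on the map, however complicated the
isotopies are.

Two steps of the proof have parallels in M.~Mimura's work \cite{Mim} on
quasi-homomorphisms of special linear groups over euclidean rings. There, elementary
matrices generate the group but need not generate it boundedly. He overcomes this by
showing that one elementary factor does not change the value of a homogeneous
quasi-homomorphism at all \cite[Section 3]{Mim}. His tool is that a normalized
subgroup on which the quasi-homomorphism vanishes may be discarded
\cite[Lemma 2.6]{Mim}. The first idea has an analogue here. In place
of elementary matrices we take diffeomorphisms that alter a single coordinate of a
chart. We have no bound on the number of such factors, so we show that one factor
causes no loss in $\delta'$. This is the Claim in Section~\ref{sec:fill}. The second
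idea, in the higher-degree form of Lemma~\ref{lem:normal}, lets us replace
diffeomorphisms by isotopies.

Three further debts should be recorded. Working in the complement of a skeleton
comes from \cite{BIP} and \cite{Ts1}. Reparametrizing a family in a way that depends
on the position in $V$ is modelled on W.~Thurston's fragmentation argument
\cite{Th}, which applies to families close to the identity. The uniform control of
primitives in our double complexes follows \cite{MN}.

\section{\textbf{Preliminaries on bounded cohomology and fibrewise diffeomorphisms}}
\label{sec:pre}

From now on $n\geq3$. A map from a compact space to a group of compactly supported
$C^r$ diffeomorphisms is called \textit{continuous} if all its values are supported
in one compact set and it is continuous for the $C^r$ topology.

\begin{defn}\label{def:groups}
Let $d\geq0$ and $\Omega=[0,1]\times\R^d$.
\begin{itemize}
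\item $\cG_d(V)$ is the group of compactly supported $C^r$ diffeomorphisms of
$\R^d\times V$ that preserve the $\R^d$-coordinate.
\item $\Gamma_d(V)$ is the subgroup of elements joined to $1$ by a continuous path
in $\cG_d(V)$. In particular $\Gamma_0(V)=\Diff^r_c(V)_0$.
\item $\cP_d(V)$ is the group of compactly supported $C^r$ diffeomorphisms of
$\Omega\times V$ that preserve the $\Omega$-coordinate and are the identity on
$\{0\}\times\R^d\times V$.
\end{itemize}
We view $a\in\cP_d(V)$ as an isotopy $(a_\tau)_{\tau\in[0,1]}$ in $\Gamma_d(V)$, and
we define the homomorphism $\ev\colon\cP_d(V)\to\Gamma_d(V)$ by $\ev(a)=a_1$.
\end{defn}

A continuous path can be cut into short pieces, and each piece can be replaced by a
geodesic homotopy. Hence every element of $\Gamma_d(V)$ is the endpoint of a $C^r$
isotopy that is stationary near $\tau=0$ and near $\tau=1$.

\begin{defn}\label{def:tame}
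Fix a smooth triangulation of $V$. A \textit{skeleton} is the image of its
$(n-2)$-skeleton under a compactly supported smooth diffeomorphism of $V$. Let $\cB$
be the set of skeleta. Let $Y$ be a compact metric space and
$\Phi\colon Y\to\cP_d(V)$ a continuous map.
\begin{itemize}
\item We say that $\Phi$ is \textit{frozen at} $\beta\in\cB$ \textit{over}
$T\subset Y$ if there is an open set $O\supset\beta$ such that the restriction of
$\Phi(y)$ to $\Omega\times O$ is the same for all $y\in T$.
\item We say that $\Phi$ is $\delta$-\textit{tame} if it is frozen at some skeleton
over every subset of diameter at most $\delta$.
\end{itemize}
We use the same words for maps to $\Gamma_d(V)$, with $\R^d$ in place of $\Omega$.
\end{defn}

Both properties are preserved when $\Phi$ is multiplied on the left by a fixed
element, and when it is composed with $\ev$.

We use two known sources of bounded acyclicity. One is amenability \cite{Gr}. The
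other is the following special case of \cite[Theorem 1.3]{CFLM}, which builds on
\cite{Mon2}.

\begin{thm}\label{thm:ccc}$($\cite{CFLM}$)$
Let $G$ be a group. Suppose that for each finitely generated subgroup $H$ there is
$t\in G$ such that $H$ commutes with $t^pHt^{-p}$ for all $p\geq1$. Then $G$ is
boundedly acyclic.
\end{thm}

If $H_b^q(G)=0$, then by the open mapping theorem there is a constant $C$ such that
each bounded $q$-cocycle $c$ has a primitive of norm at most $C\|c\|_\infty$. We
need this constant to be independent of the manifold.

\begin{lem}\label{lem:uniform}
Fix $d$ and $q>0$. Suppose that $H_b^q(\Gamma_d(W))=0$ for every $n$-manifold $W$.
Then one constant $C$ serves for all $W$.
\end{lem}

\begin{proof}
Otherwise, choose $W_1,W_2,\ldots$ whose best constants tend to infinity, and let
$W$ be their disjoint union. Each $\Gamma_d(W_i)$ is a retract of $\Gamma_d(W)$. So
a constant for $W$ serves for every $W_i$, a contradiction.
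\end{proof}

The next lemma says when a normal subgroup may be discarded. It is a standard case
of the Hochschild--Serre spectral sequence; see \cite[Section 12]{Mon1} and
\cite[Section 2]{MN}.

\begin{lem}\label{lem:normal}
Let $H$ be a normal subgroup of $G$ with $H_b^q(H)=0$ for $0<q<k$. Then
$H_b^q(G/H)\to H_b^q(G)$ is bijective for $q<k$ and injective for $q=k$.
\end{lem}

\begin{proof}
Put $Q=G/H$ and consider the double complex $\ell^\infty(Q^{p+1}\times G^{q+1})^G$.
Since $G$ acts freely on $G^{q+1}$, the $q$-th row is a resolution of $C_b^q(G)$.
Hence the total complex computes $H_b^*(G)$. The $p$-th column consists of bounded
families, indexed by $Q^p$, of cochains in the complex
$\ell^\infty(G^{\bullet+1})^H$, which computes $H_b^*(H)$. By the open mapping
theorem the column is exact in degrees $0<q<k$. Its cohomology in degree zero is
$C_b^p(Q)$. The spectral sequence thus has $H_b^*(Q)$ as its bottom row and zero in
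rows $1,\ldots,k-1$. Its edge map is the map in the statement.
\end{proof}

The following lemma is the only place where the hypothesis $n\geq3$ is essential.
The displacement in its proof is the one used for portable manifolds in \cite{BIP}.

\begin{lem}\label{lem:handle}
For every $\beta\in\cB$, the group $\Gamma_d(V\setminus\beta)$ is boundedly acyclic.
\end{lem}

\begin{proof}
A finitely generated subgroup is supported in a product $C\times K$ of compact sets
$C\subset\R^d$ and $K\subset V\setminus\beta$. Take the handle decomposition dual to
the triangulation, with the handles of index at least two so close to $\beta$ that
they miss $K$. We see that $K$ lies in the interior $W$ of a compact submanifold of
$V\setminus\beta$ made of $0$-handles and $1$-handles. Let $L$ be its core graph.
Every compact subset of $W$ can be pushed into any neighbourhood of $L$ by an
element of $\Diff_c^\infty(W)_0$.

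As $n\geq3$, general position gives $F_0\in\Diff^\infty_c(W)_0$ with
$F_0(L)\cap L=\emptyset$. Choose a relatively compact neighbourhood $U$ of $L$ in
$W$ with $F_0(U)\cap U=\emptyset$. Choose $\psi\in\Diff^\infty_c(W)_0$ that pushes
$K\cup U\cup F_0(U)$ into $U$. Then $(F_0\psi)^p(U)\subset F_0(U)$ for all $p\geq1$.
Hence $F=\psi^{-1}(F_0\psi)\psi$ satisfies $F^p(K)\cap K=\emptyset$ for all
$p\geq1$.

Let $(F^{\tau})$ be a compactly supported smooth isotopy of $W$ from $1$ to $F$. Let
$\chi\colon\R^d\to[0,1]$ be smooth, compactly supported and equal to $1$ on $C$. The
element $t(x,w)=(x,F^{\chi(x)}(w))$ lies in $\Gamma_d(V\setminus\beta)$, and all its
positive powers displace $C\times K$. Theorem~\ref{thm:ccc} applies.
\end{proof}

\section{\textbf{Proof of Theorem~\ref{thm:fill}}}\label{sec:fill}

Write $\cP=\cP_d(V)$ and $N=n+d$. Let $D$ be the closed unit ball of $\R^q$, let $S$
be its boundary, and let $\Phi\colon S\to\cP$ be $\delta$-tame.

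We call a continuous map $s\colon S\to\cP$ \textit{elementary} if there is a chart
$U\cong\R\times\R^{n-1}$ of $V$ such that all $s(y)$ are supported in one compact
subset of $\Omega\times U$ and have the form
$$
s(y)(\omega,t,z)=(\omega,\sigma_y(\omega,t,z),z).
$$
Each function $\sigma_y$ has positive derivative in $t$. Therefore convex
combinations of such functions again define diffeomorphisms, even when the weights
are smooth functions of $(\omega,z)$.

We first write $\Phi$ as a product of elementary maps, without disturbing the places
where it is frozen.

\begin{lem}\label{lem:factor}
There are continuous maps $\Phi^0=1,\Phi^1,\ldots,\Phi^L=\Phi$ from $S$ to $\cP$
such that the following hold:
\begin{itemize}
\item[$(1)$] Each map $y\mapsto\Phi^i(y)\Phi^{i-1}(y)^{-1}$ is elementary.
\item[$(2)$] If $O\subset V$ and $\Phi(y)=\Phi(y')$ on $\Omega\times O$, then
$\Phi^i(y)=\Phi^i(y')$ on $\Omega\times O$ for every $i$.
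\end{itemize}
\end{lem}

\begin{proof}
Choose a compact set $K\subset V$ such that all $\Phi(y)$ are supported in
$\Omega\times K$. Choose a Riemannian metric on $V$, charts $U_1,\ldots,U_m$
diffeomorphic to $\R^n$, and smooth functions $\mu_j\geq0$ with compact support in
$U_j$, whose sum is at most $1$ and equals $1$ on $K$.

Let $g$ be a diffeomorphism of $V$ that is supported in $K$ and $C^1$-close to $1$.
Put
$$
g_j(p)=\exp_p\bigl((\mu_1(p)+\cdots+\mu_j(p))\exp_p^{-1}g(p)\bigr).
$$
Then $g_0=1$ and $g_m=g$. The maps $g_{j-1}$ and $g_j$ agree outside $\supp\mu_j$
and send $\supp\mu_j$ into $U_j$. Pass from $g_{j-1}$ to $g_j$ by exchanging their
$n$ coordinate functions in $U_j$ one at a time. This gives a sequence of $mn+1$
maps from $1$ to $g$. All of them are $C^1$-close to $1$, so they are
diffeomorphisms. Each is obtained from the preceding one by composing on the left
with a diffeomorphism that alters one coordinate of one chart and is supported in a
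fixed compact subset of that chart. Moreover, the value of each of them at $p$ is a
smooth function of the pair $(p,g(p))$, and it is $p$ when $g(p)=p$.

For $\lambda\in[0,1]$ define $\Phi^{[\lambda]}$ by
$\Phi^{[\lambda]}(y)_\tau=\Phi(y)_{\lambda\tau}$. Then $\Phi^{[0]}=1$,
$\Phi^{[1]}=\Phi$, and each $\Phi^{[\lambda]}$ has property $(2)$. Subdivide $[0,1]$
finely. For consecutive points $\lambda<\lambda'$, the element
$\Phi^{[\lambda']}(y)\Phi^{[\lambda]}(y)^{-1}$ is $C^1$-close to $1$ on each fibre
$\{\omega\}\times V$, uniformly in $y$ and $\omega$. Apply the construction above on
each fibre, and multiply the results on the right by $\Phi^{[\lambda]}(y)$. We get a
sequence of continuous maps $S\to\cP$ from $\Phi^{[\lambda]}$ to $\Phi^{[\lambda']}$
that satisfies $(1)$. The value of each term at a point of $\Omega\times V$ depends
only on the values of $\Phi^{[\lambda]}(y)$ and $\Phi^{[\lambda']}(y)$ at that
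point. This gives $(2)$.
\end{proof}

We have no control over $L$. So we look for a property that passes from
$\Phi^{i-1}$ to $\Phi^i$ with no loss. Put
$$
\varepsilon=\delta/12,\qquad\eta=\varepsilon/N,\qquad\delta'=\eta/4.
$$
Let $D'=\{y:|y|\leq1-\varepsilon\}$. Let $B_v$, for $v$ in a finite index set, be
the closed balls of diameter $\eta$ centred at the points of an $\eta/4$-net of
$D'$. They lie in the interior of $D$, and every subset of $D'$ of diameter at most
$\delta'$ lies in one of them.

For each $e\in S$, tameness gives an open neighbourhood $O_e$ of a skeleton such
that $\Phi(e')=\Phi(e)$ on $\Omega\times O_e$ whenever $e'\in S$ and
$|e'-e|\leq\delta/2$. By Lemma~\ref{lem:factor},
\begin{equation}\label{eq:boundary}
\Phi^i(e')=\Phi^i(e)\ \text{ on }\Omega\times O_e
\qquad(|e'-e|\leq\delta/2,\ 0\leq i\leq L).
\end{equation}
We call a continuous map $\Psi\colon D\to\cP$ an \textit{admissible extension} of
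$\Phi^i$ if it satisfies the following conditions:
\begin{itemize}
\item[$(a)$] $\Psi=\Phi^i$ on $S$.
\item[$(b)$] If $e\in S$ and $|y-e|\leq2\varepsilon$, then $\Psi(y)=\Phi^i(e)$ on
$\Omega\times O_e$.
\item[$(c)$] Over each $B_v$, the map $\Psi$ is frozen at some skeleton.
\end{itemize}

An admissible extension is $\delta'$-tame. Indeed, a subset of $D$ of diameter at
most $\delta'$ either lies in $D'$, and then in some $B_v$, or lies within
$2\varepsilon$ of a point of $S$. The constant map $1$ is an admissible extension of
$\Phi^0$. Theorem~\ref{thm:fill} is therefore reduced to the following assertion.

\bigskip
\textbf{Claim.} \textit{If $\Phi^{i-1}$ has an admissible extension, then so does
$\Phi^i$.}
\bigskip

We prepare two lemmas. The first shows that a coordinate line needs to meet only a
bounded number of skeleta. For a chart $U\cong\R\times\R^{n-1}$, define
$\pi\colon\Omega\times U\to\Omega\times\R^{n-1}$ by $\pi(\omega,t,z)=(\omega,z)$.

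\begin{lem}\label{lem:general}
Let $K\subset\Omega\times U$ be compact. Let $\gamma_v\in\cP$, $\beta_v\in\cB$ and
open sets $O_v\supset\beta_v$ be given for finitely many indices $v$. Then there are
skeleta $\beta'_v\subset O_v$ such that no point belongs to more than $N$ of the
compact sets
$$
A_v=\pi\bigl(K\cap\gamma_v(\Omega\times\beta_v')\bigr).
$$
\end{lem}

\begin{proof}
Take a compact set $K'\subset V$ whose interior contains the projection to $V$ of
every $\gamma_v^{-1}(K)$. Choose compactly supported smooth vector fields
$\xi_1,\ldots,\xi_\ell$ that span the tangent spaces over $K'$. For
$\lambda\in\R^\ell$ let $h_\lambda$ be the composition of their flows for the times
$\lambda_1,\ldots,\lambda_\ell$. Let $\Lambda$ be a small open ball around $0$ in
$\R^\ell$. Then $h_\lambda(\beta_v)\subset O_v$ for $\lambda\in\Lambda$, and the map
$\lambda\mapsto h_\lambda(b)$ is a submersion at every $\lambda\in\Lambda$ with
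$h_\lambda(b)\in K'$.

Fix $N+1$ distinct indices $v$, and for each of them an open simplex of $\beta_v$.
Consider the tuples $(\omega,(\lambda_v,b_v)_v)$, with $b_v$ in the chosen simplex,
such that $h_{\lambda_v}(b_v)$ is interior to $K'$ and
$\gamma_v(\omega,h_{\lambda_v}(b_v))\in\Omega\times U$ for each $v$. They form a
manifold. Now require that these $N+1$ points have the same $z$-coordinate. This
imposes $N(n-1)$ equations of class $C^1$, which are independent already in the
variables $\lambda_v$. The solutions form a $C^1$ manifold, possibly with boundary,
of dimension at most
$$
(d+1)+(N+1)(\ell+n-2)-N(n-1)=(N+1)\ell-1.
$$
Its projection to $\Lambda^{N+1}$ thus has measure zero. There are only countably
many choices of indices and simplices. Hence $\beta_v'=h_{\lambda_v}(\beta_v)$ has
the required property for almost every choice of the $\lambda_v$.
\end{proof}

The second lemma shows that a bounded number of the balls $B_v$ can be collapsed by
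a small motion.

\begin{lem}\label{lem:collapse}
For each set $J$ of at most $N$ indices, there is a continuous map
$f_J\colon D\to D$ that is the identity on $S$, is constant on $B_v$ for every
$v\in J$, and satisfies $|f_J(y)-y|\leq\varepsilon$.
\end{lem}

\begin{proof}
The components of $\bigcup_{v\in J}B_v$ are disjoint compact sets. They miss $S$ and
have diameter at most $N\eta=\varepsilon$. Pick a point $y_C$ in each component $C$.
Put $u(y)=y_C-y$ on $C$ and $u=0$ on $S$. By Tietze's theorem, $u$ extends to a
continuous map from $D$ to the closed ball of radius $\varepsilon$. Let $f_J(y)$ be
the point of $D$ nearest to $y+u(y)$.
\end{proof}

\begin{proof}[Proof of the Claim]
Let $\Psi$ be an admissible extension of $\Phi^{i-1}$. Put
$s(y)=\Phi^i(y)\Phi^{i-1}(y)^{-1}$, and let $U$ and $\sigma_y$ be as in the
definition of an elementary map. Let $K\subset\Omega\times U$ be a compact set that
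contains the supports of all $s(y)$. Extend $\sigma_y$ from $y\in S$ to $y\in D$ by
$$
\sigma_y=
\begin{cases}
\sigma_{y/|y|}&(|y|\geq1/2),\\
2|y|\,\sigma_{y/|y|}+(1-2|y|)\,t&(|y|\leq1/2),
\end{cases}
$$
where $\sigma_0=t$. This extends $s$ to a continuous map $D\to\cP$ with supports in
$K$.

By $(c)$, for each $v$ there are $\gamma_v\in\cP$ and an open neighbourhood $O_v$ of
a skeleton such that $\Psi(y)=\gamma_v$ on $\Omega\times O_v$ for all $y\in B_v$.
Take $\beta'_v\subset O_v$ and $A_v$ from Lemma~\ref{lem:general}. As $J$ runs over
the sets of at most $N$ indices, the open sets
$$
W_J=(\Omega\times\R^{n-1})\setminus\bigcup_{v\notin J}A_v
$$
cover $\Omega\times\R^{n-1}$. Choose a smooth partition of unity $(\chi_J)$ with
$\supp\chi_J\subset W_J$. For $y\in D$, define $\tilde s(y)$ to be the identity
outside $\Omega\times U$, and on $\Omega\times U$ put
$$
\tilde s(y)(\omega,t,z)=
\Bigl(\omega,\ \sum_J\chi_J(\omega,z)\,\sigma_{f_J(y)}(\omega,t,z),\ z\Bigr).
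$$
Then $\tilde s\colon D\to\cP$ is continuous, with supports in $K$. We show that
$\Psi'(y)=\tilde s(y)\Psi(y)$ is an admissible extension of $\Phi^i$.

$(a)$ If $y\in S$, then $f_J(y)=y$ for all $J$. So $\tilde s(y)=s(y)$ and
$\Psi'(y)=\Phi^i(y)$.

$(b)$ Let $e\in S$ and $|y-e|\leq2\varepsilon$. For every $J$ we have
$|f_J(y)-e|\leq3\varepsilon\leq1/4$. Hence $s(f_J(y))=s(e')$, where
$e'=f_J(y)/|f_J(y)|$ satisfies $|e'-e|\leq6\varepsilon=\delta/2$. By
\eqref{eq:boundary} and condition $(b)$ for $\Psi$, on $\Omega\times O_e$ we have
$$
s(f_J(y))\Psi(y)=s(e')\Phi^{i-1}(e')=\Phi^i(e')=\Phi^i(e).
$$
The right-hand side does not depend on $J$. Therefore the convex combination
$\tilde s(y)$ also satisfies $\tilde s(y)\Psi(y)=\Phi^i(e)$ on $\Omega\times O_e$.

$(c)$ Fix $v$. The closed set $Z_v=\bigcup_{J\not\ni v}\supp\chi_J$ is disjoint from
$A_v$. So the compact set $K_v=K\cap\pi^{-1}(Z_v)$ is disjoint from
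$\gamma_v(\Omega\times\beta'_v)$. At a point of $K\setminus K_v$, only the sets $J$
containing $v$ contribute to $\tilde s$, and for these $f_J$ is constant on $B_v$.
Thus the restriction of $\tilde s(y)$ to the complement of $K_v$ is independent of
$y\in B_v$. Remove from $O_v$ the projection to $V$ of $\gamma_v^{-1}(K_v)$. What
remains is an open neighbourhood $O'_v$ of $\beta'_v$. On $\Omega\times O'_v$, the
map $\Psi'(y)=\tilde s(y)\gamma_v$ is independent of $y\in B_v$.
\end{proof}

Applying the Claim $L$ times proves Theorem~\ref{thm:fill}.\hfill$\square$

\section{\textbf{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:mcg}}}
\label{sec:main}

We shall prove, by induction on $k\geq1$, the statement
\begin{equation}\label{eq:induction}
H_b^k(\Gamma_d(V))=0\quad\text{for all $d\geq0$ and all $n$-manifolds $V$.}
\end{equation}
The case $d=0$ is Theorem~\ref{thm:main}. For $k=1$ there is nothing to prove, since
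$H_b^1$ vanishes for every group. Let $k\geq2$ and assume \eqref{eq:induction} in
all lower positive degrees. Fix $d$ and $V$, and write $\Gamma=\Gamma_d(V)$ and
$\cP=\cP_d(V)$. Let $c\in C_b^k(\Gamma)$ be a cocycle.

The argument has three parts. We cut the simplices of $\cP$ into boundedly many
frozen pieces, we find a bounded primitive of $c$ on frozen simplices, and we
descend from $\cP$ to $\Gamma$. Let $\Delta^q$ be the standard simplex, with
vertices $v_0,\ldots,v_q$.

\begin{lem}\label{lem:simplices}
There are $\delta>0$ and $\delta$-tame maps $\Phi_a\colon\Delta^q\to\cP$, for all
$q\leq k$ and $a=(a^0,\ldots,a^q)\in\cP^{q+1}$, with the following properties:
\begin{itemize}
\item[$(1)$] $\Phi_a(v_j)=a^j$, and $\Phi_{ga}=g\Phi_a$ for $g\in\cP$.
\item[$(2)$] The $j$-th face of $\Phi_a$ is the map attached to the tuple obtained
from $a$ by omitting $a^j$.
\end{itemize}
\end{lem}

\begin{proof}
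The case $q=0$ is clear. Suppose that $\delta$-tame maps with these properties exist
in all dimensions less than $q$. For $a\in\cP^{q+1}$, the maps attached to the faces
of $a$ fit together to a continuous map $\Phi_a^\partial$ on $\partial\Delta^q$.

Put $\kappa=1/(2q+2)$. On each simplex of dimension at most $q$, define a self-map
$\rho$ in barycentric coordinates by
$$
\rho(t)_j=\frac{\max(t_j-\kappa,0)}{\sum_l\max(t_l-\kappa,0)}.
$$
These maps are uniformly continuous, fix the vertices, and commute with the
inclusions of faces. If $T\subset\partial\Delta^q$ has diameter at most $\kappa$,
then some coordinate is at most $\kappa$ on all of $T$. Hence $\rho(T)$ lies in one
face of dimension $q-1$. It follows that $\Phi_a^\partial\circ\rho$ is
$\delta_1$-tame for some $\delta_1>0$ independent of $a$.

Replace every map already constructed by its composition with $\rho$. This keeps
$(1)$ and $(2)$, and it keeps tameness with a smaller constant. For $a$ with
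$a^0=1$, extend $\Phi_a^\partial\circ\rho$ over $\Delta^q$ by
Theorem~\ref{thm:fill}, using a fixed homeomorphism of $\Delta^q$ with the ball. For
the other tuples, define $\Phi_a$ by left translation. The new tameness constant is
independent of $a$.
\end{proof}

We evaluate $c$ on a continuous simplex $\theta\colon\Delta^k\to\Gamma$ through its
vertices, so that $c(\theta)=c(\theta(v_0),\ldots,\theta(v_k))$. Let $\Sigma_q$ be
the set of continuous maps $\Delta^q\to\Gamma$ that are frozen at some skeleton over
the whole of $\Delta^q$. These sets are closed under taking faces and under left
translation.

\begin{lem}\label{lem:primitive}
There is a bounded $\Gamma$-invariant function $b$ on $\Sigma_{k-1}$ such that
$c(\theta)=b(\partial\theta)$ for all $\theta\in\Sigma_k$.
\end{lem}

\begin{proof}
For $I=(\beta_0,\ldots,\beta_p)\in\cB^{p+1}$, put
$$
\Gamma_I=\Gamma_d\bigl(V\setminus(\beta_0\cup\cdots\cup\beta_p)\bigr)\subset\Gamma.
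$$
Let $\Sigma_q^I$ be the set of simplices in $\Sigma_q$ that are frozen at each of
$\beta_0,\ldots,\beta_p$. We define two double complexes.
\begin{itemize}
\item $E^{p,q}$ consists of the uniformly bounded families $(f_I)_{I\in\cB^{p+1}}$
with $f_I\in C_b^q(\Gamma_I)$.
\item $F^{p,q}$ consists of the uniformly bounded families $(f_I)_{I\in\cB^{p+1}}$
with $f_I\in\ell^\infty(\Sigma_q^I)^\Gamma$.
\end{itemize}
The vertical differential is the simplicial coboundary. The horizontal differential
is the alternating sum of the restrictions obtained by omitting one entry of $I$.

If $\theta\in\Sigma_q^I$, then $\theta(v_0)^{-1}\theta$ is a continuous simplex that
starts at $1$ and is supported away from the skeleta in $I$. So its values lie in
$\Gamma_I$. Evaluation on its vertices defines a map of double complexes $E\to F$.

The total complex of $E$ has no cohomology in degree $k$. To see this, consider the
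vertical cohomology in bidegree $(p,q)$ with $p+q=k$. For $p=0$ it vanishes by
Lemma~\ref{lem:handle}; the primitives are uniformly bounded because the groups
$\Gamma_d(V\setminus\beta)$ are all isomorphic. For $0<q<k$ it vanishes by the
induction hypothesis and Lemma~\ref{lem:uniform}. Finally, the vertical cohomology
in degree $q=0$ is the complex $\ell^\infty(\cB^{\bullet+1})$, which is exact in
positive degrees.

On the other hand, each augmented row
$$
0\to\ell^\infty(\Sigma_q)^\Gamma\to F^{0,q}\to F^{1,q}\to\cdots
$$
is exact. Indeed, choose for each $\Gamma$-orbit in $\Sigma_q$ a skeleton
$\beta(\theta)$ at which its members $\theta$ are frozen. Then
$(hf)_I(\theta)=f_{(\beta(\theta),I)}(\theta)$ is a bounded contracting homotopy.
Hence the augmentation identifies the cohomology of
$\ell^\infty(\Sigma_\bullet)^\Gamma$ with that of the total complex of $F$.

The restrictions of $c$ form an element of $E^{0,k}$ that is closed under both
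differentials. It is therefore a total coboundary, and so is its image in $F^{0,k}$.
That image is the augmentation of the cocycle $\theta\mapsto c(\theta)$ on
$\Sigma_k$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $\ev^*c$ is the coboundary of a bounded cochain on $\cP$. Take
$\delta$ and $\Phi_a$ from Lemma~\ref{lem:simplices}, and put
$\theta_a=\ev\circ\Phi_a$. Let $\Sd$ be an iterate of the barycentric subdivision
operator that cuts $\Delta^q$ into simplices of diameter at most $\delta$ for all
$q\leq k$. Then $\Sd\,\theta_a$ is a linear combination of elements of $\Sigma_q$.

Let $\Pi$ be the usual natural chain homotopy with
$1-\Sd=\partial\Pi+\Pi\partial$. In each degree, $\Sd$ and $\Pi$ are given by fixed
finite chains in the standard simplex. So they are bounded for the $\ell^1$-norm and
commute with left translations. For $a\in\cP^{k+1}$, the cocycle identity and
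Lemma~\ref{lem:primitive} give
$$
(\ev^*c)(a)=c(\theta_a)=c(\Sd\,\theta_a)+c(\Pi\partial\theta_a)
=b(\Sd\,\partial\theta_a)+c(\Pi\partial\theta_a).
$$
By Lemma~\ref{lem:simplices}, this says that $\ev^*c$ is the coboundary of
$$
a'\mapsto b(\Sd\,\theta_{a'})+c(\Pi\theta_{a'})\qquad(a'\in\cP^k),
$$
which is bounded and $\cP$-invariant.

It remains to descend to $\Gamma$. Let $P\subset\cP$ be the subgroup of isotopies
that are stationary near $\tau=0$ and near $\tau=1$. The map
$\ev\colon P\to\Gamma$ is surjective. After identifying $(0,1)$ with $\R$, its
kernel is $\cG_{d+1}(V)$. The subgroup $\Gamma_{d+1}(V)$ is normal in $P$, because
conjugation preserves continuous paths. The quotient
$\cG_{d+1}(V)/\Gamma_{d+1}(V)$ is abelian, because translation in the new coordinate
deforms any two elements to elements with disjoint supports.

Now factor $\ev$ as
$$
P\longrightarrow P/\Gamma_{d+1}(V)\longrightarrow\Gamma.
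$$
The kernel of the first map has no bounded cohomology in degrees $1,\ldots,k-1$, by
the induction hypothesis. The kernel of the second map is abelian, hence boundedly
acyclic. By Lemma~\ref{lem:normal}, the map $H_b^k(\Gamma)\to H_b^k(P)$ is
injective. We have shown that it kills the class of $c$, so this class is zero. This
proves \eqref{eq:induction} in degree $k$ and completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mcg}]
The normal subgroup $\Diff^r(M)_0$ of $\Diff^r(M)$ is boundedly acyclic by
Theorem~\ref{thm:main}. Apply Lemma~\ref{lem:normal} for every $k$.
\end{proof}

\begin{rem}
For $n=2$, Section~\ref{sec:fill} remains valid, and a skeleton is a discrete set.
What fails is Lemma~\ref{lem:handle}, since a graph in a surface cannot in general
be displaced from itself. By \cite{BHW}, the hypothesis $n\geq3$ cannot be dropped.

Our argument does not cover homeomorphism groups. Lemma~\ref{lem:factor} uses the
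openness of diffeomorphisms in the $C^1$ topology, and Lemma~\ref{lem:general} uses
a dimension count for $C^1$ maps. We do not know whether the identity component of
the homeomorphism group of every closed manifold of dimension three or four is
boundedly acyclic.
\end{rem}

\end{document}
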